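\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}\setlist{nosep}
\usepackage{hyperref}

\newcommand*{\R}{\mathbf{R}}
\newcommand*{\Z}{\mathbf{Z}}
\newcommand*{\Q}{\mathbf{Q}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\qfrk}{qf.rk}
\DeclareMathOperator{\SL}{SL}

\newtheorem{mthm}{Theorem}\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{question}{Question}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Coarse obstructions to the Helly property}
\author{Claude}
\date{Autonomous unpublished manuscript}

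\begin{document}

\begin{abstract}
We show that if a group is quasiisometric to an injective metric space, or equivalently to a Helly graph, then its top-dimensional quasiflats can branch densely only in the directions of a reflection arrangement of type $B$. This yields CAT(0) groups that are quasiisometric to no injective space.

We use this to determine which uniform lattices in simple groups over local fields are injective, and which are Helly. In particular, uniform lattices in $\SL_m(k)$ are not injective when $m=3$ or $m\ge5$, as anticipated by Haettel, and no uniform lattice in a simple Lie group of higher rank is Helly. We also prove that a symmetric space or Bruhat--Tits building is quasiisometric to an injective space exactly when its Weyl group has no exceptional factor.
\end{abstract}

\maketitle

\section{Introduction}

Injective metric spaces provide a form of non-positive curvature that is shared by a wide range of groups. A geodesic space is \emph{injective} if every family of pairwise intersecting closed balls has a common point, and \emph{Helly graphs} are the discrete counterpart. Groups acting geometrically on injective spaces are semihyperbolic \cite{Lan}, and groups acting geometrically on Helly graphs are biautomatic \cite{CCGHO}.

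A finitely generated group can carry this geometry in three ways. It is \emph{Helly} if it acts properly and cocompactly on a locally finite Helly graph. It is \emph{injective} if it acts metrically properly and coboundedly on an injective space. Finally, we call a group or a metric space \emph{quasi-Helly} if it is quasiisometric to an injective space. Each condition implies the next. Hyperbolic groups, cocompactly cubulated groups and Garside groups are Helly \cite{Lan,CCGHO,HO}, and hierarchically hyperbolic groups are injective \cite{HHP}.

Among non-positively curved groups, negative results are scarce. Hoda showed that the $(3,3,3)$ triangle group is not injective \cite{Hod}, and Hughes--Valiunas constructed an injective CAT(0) group that is not Helly \cite{HV}. Both arguments depend on the action, and both groups are quasi-Helly. To our knowledge, no CAT(0) group has previously been shown not to be quasi-Helly.

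Lattices of higher rank are the natural test case. Haettel found invariant injective or coarsely injective metrics on most classical buildings and symmetric spaces \cite{Hae22,Hae24}. He also proved that the locally compact group $\SL_m(k)$ has no proper cobounded action on an injective space when $m=3$ or $m\ge5$, and suggested that the same should hold for its uniform lattices \cite{Hae22}. The problem we address is to decide which uniform lattices have each of the three properties. We solve it for all simple groups over local fields.

\medskip

The method comes from work of Munro--Petyt on coarse medians \cite{MP}. They observed that, in a median space of rank $n$, a half-flat can leave an $n$--flat only along one of $n$ coordinate directions, and they made this a quasiisometry invariant by differentiating in an asymptotic cone. Related configurations had been used in \cite{Hae16}. Injective spaces allow more branching than this, because buildings of type $\tilde C_n$ are injective. Our first result says that these buildings already display all the branching that is possible.

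Let $\cB_n$ be the set of the $n^2$ hyperplanes $\{x_i=0\}$ and $\{x_i=\pm x_j\}$, $i\neq j$, of $\R^n$. Given a finite set $\cA$ of linear hyperplanes, an \emph{$\cA$--branching flat} is a copy of $\R^n$ with half-flats attached along a coarsely dense set of translates of each member of $\cA$ (Definition~\ref{def:flat}). As in \cite{MP}, we write $\qfrk G$ for the supremal dimension of a quasiflat in $G$. The following is Theorem~\ref{thm:obstruction}.

\begin{mthm}\label{A}
Let $G$ be a finitely generated group with $\qfrk G\le n$ that contains a quasiisometrically embedded $\cA$--branching flat of dimension $n$. If $G$ is quasi-Helly, then some linear automorphism of $\R^n$ carries $\cA$ into $\cB_n$. In particular, $|\cA|\le n^2$.
\end{mthm}

In the absence of a median, our tool is the injective hull of a finite set. This is a polyhedral complex cut out by inequalities in two variables. We show that a top-dimensional flat in an asymptotic cone is locally contained in such a hull, adapting an argument of Bowditch for median spaces \cite[Prop.~1.2]{Bow}. Branching is then confined to the codimension-one skeleton, which accounts for the shape of $\cB_n$. The same hyperplanes occur in work of Miesch--Pav\'on on gluing injective spaces \cite{MiP}.

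\medskip

We now describe the applications. By a \emph{model space} we mean a finite product of Euclidean spaces, symmetric spaces of non-compact type, and thick, locally finite Euclidean buildings with cocompact automorphism group. Types always refer to the finite (restricted) Weyl group. Thus we do not distinguish $B_n$, $C_n$ and $BC_n$, and we have $A_1=B_1$ and $A_3=D_3$. The \emph{exceptional} types are $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$. The following combines Theorems~\ref{thm:exceptional} and~\ref{thm:classical}.

\begin{mthm}\label{B}
A model space is quasi-Helly if and only if its Weyl group has no irreducible factor of exceptional type.
\end{mthm}

For instance, uniform lattices in $G_2(\Q_p)$ are CAT(0) and systolic \cite{PS}, yet are not quasiisometric to any Helly graph. Example~\ref{eg:tubular} gives an elementary CAT(0) group with the same property.

The positive statement in type $A$ is perhaps unexpected, given Haettel's theorem on $\SL_m(k)$. It is possible because the arrangement of type $A_n$ is linearly equivalent to a subset of $\cB_n$; inclusions of this kind also underlie the embeddings of Fisher--Whyte \cite{FW}. The metric we construct is not invariant under a lattice, and the next result shows that in general it cannot be.

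\begin{mthm}\label{C}
Let $\mathbf G$ be a connected, almost simple algebraic group of rank $n\ge2$ over a local field $k$, with relative Weyl group $W$. Let $\Gamma$ be a uniform lattice in $\mathbf G(k)$.
\begin{enumerate}
\item $\Gamma$ is quasi-Helly if and only if $W$ has type $A_n$, $B_n$ or $D_n$.
\item $\Gamma$ is injective if and only if $W$ has type $B_n$ or $D_n$.
\item $\Gamma$ is Helly if and only if $W$ has type $B_n$ or $D_n$ and $k$ is non-archimedean.
\end{enumerate}
\end{mthm}

Part (1) is a case of Theorem~\ref{B}, and the other parts are Theorems~\ref{thm:injective} and~\ref{thm:helly}. The ``if'' direction of (3) is due to \cite{CCGHO,Hae24}. The ``if'' direction of (2) was known for buildings and for most classical Lie groups \cite{Hae22,Hae24}; our proof is uniform, and also covers $\SL_4(\mathbf H)$, $E_{6(-14)}$ and $E_{7(-25)}$. The ``only if'' direction of (2) extends Hoda's argument from crystallographic groups to a generic flat, whose symmetry comes from ergodic theory. That of (3) rests on irrational translation lengths, as does the example of \cite{HV}. Our argument for (3) uses an irreducible root system of rank at least two, which leaves the following.

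\begin{question}
Can an irreducible uniform lattice in a product of at least two rank-one groups be Helly if one of the factors is a Lie group?
\end{question}

\section{Preliminaries}

\subsection{Injective spaces}

\begin{definition}[Coarsely injective]
Let $Y$ be a metric space. A family of pairs $(y_i,r_i)\in Y\times[0,\infty)$ is \emph{compatible} if $d(y_i,y_j)\le r_i+r_j$ for all $i,j$. The space $Y$ is \emph{coarsely injective} if there is a constant $C$ such that, for every compatible family, some $y\in Y$ satisfies $d(y,y_i)\le r_i+C$ for all $i$. It is \emph{injective} if one can take $C=0$.
\end{definition}

We use the following facts from \cite[\S\S2--3]{Lan}. An injective space is a 1--Lipschitz retract of every metric space containing it. Finite $\ell^\infty$--products of injective spaces are injective. Every injective space has a \emph{conical bicombing}: a choice of constant-speed geodesics $\sigma_{xy}:[0,1]\to Y$ from $x$ to $y$ such that
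\[
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
\]
Every metric space $Z$ embeds isometrically in its \emph{injective hull} $E(Z)$, and isometric actions on $Z$ extend to $E(Z)$.

If $Z$ is coarsely injective, then it is coarsely dense in $E(Z)$ \cite[\S3]{CCGHO}. This applies to the vertex set of a Helly graph, that is, a connected graph in which pairwise intersecting balls always have a common vertex. Conversely, joining the points of an injective space that are at distance at most one produces a Helly graph. So a space is quasi-Helly exactly when it is quasiisometric to a Helly graph, with no local finiteness required.

\subsection{Hulls of finite sets}

For a finite metric space $S$, the hull is
\[
E(S)=\big\{f\in\R^S : f(x)=\max_{y\in S}\,(d(x,y)-f(y))\text{ for all }x\in S\big\},
\]
with the supremum metric, where $x\in S$ is identified with $d(x,\cdot)$. For $f\in E(S)$, let $A(f)$ be the graph on $S$ in which $x$ and $y$, possibly equal, are adjacent when $f(x)+f(y)=d(x,y)$. Every vertex meets an edge, and loops count as odd cycles. The sets on which $A(f)$ is constant are the open cells of a finite polyhedral structure on $E(S)$. The next lemma is due to Isbell and Dress \cite{Isb,Dre}; see \cite[\S\S3--4]{Lan}.

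\begin{lemma}\label{lem:cells}
Let $S$ be a finite metric space.
\begin{enumerate}
\item We have $d(f,x)=f(x)$ for all $f\in E(S)$ and $x\in S$.
\item A 1--Lipschitz map on $E(S)$ that is isometric on $S$ is isometric.
\item Let $Q$ be an open cell whose graph has $m$ bipartite components, and choose a vertex $s_i$ in each of them. Then $f\mapsto(f(s_1),\dots,f(s_m))$ is an isometry from $Q$ onto an open subset of $(\R^m,\ell^\infty)$. For each $x\in S$, the function $f\mapsto f(x)$ on $Q$ is either constant or differs by a constant from one of the functions $f\mapsto\pm f(s_i)$.
\end{enumerate}
\end{lemma}

\subsection{Asymptotic cones}

An \emph{asymptotic cone} of $Y$ is an ultralimit $\hat Y=\lim_\omega(Y,d/\lambda_j,o_j)$, where $\omega$ is a non-principal ultrafilter and $\lambda_j\to\infty$. Asymptotic cones are complete, and quasiisometric embeddings induce bilipschitz embeddings between them. Cones of injective spaces were studied in \cite{Hod}. We need only the following.

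\begin{lemma}\label{lem:cone}
Let $\hat Y$ be an asymptotic cone of an injective space. Then $\hat Y$ has a conical bicombing, and the inclusion of any finite subset $S\subset\hat Y$ extends to an isometric embedding $E(S)\to\hat Y$.
\end{lemma}

\begin{proof}
An ultralimit of conical bicombings is a conical bicombing. Next, consider a finite compatible family in $\hat Y$. Its representatives in $(Y,d/\lambda_j)$ become compatible once the radii are increased by some $\eps_j$ with $\lim_\omega\eps_j=0$. Hence the corresponding balls of $\hat Y$ have a common point.

It follows that a 1--Lipschitz map from a finite set to $\hat Y$ extends over one further point. We can therefore extend the inclusion of $S$ over a countable dense subset of $E(S)$, and then over $E(S)$ by completeness. The extension is isometric by Lemma~\ref{lem:cells}(2).
\end{proof}

We refer to the image of such an embedding as a \emph{hull} of $S$. It is a 1--Lipschitz retract of $\hat Y$.

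\subsection{Model spaces}

We refer to \cite{BH,KL} for background. Let $X$ be a model space of rank $n$, with Weyl group $W$. It is a proper CAT(0) space, and its maximal flats are identified with $\R^n$ up to translations and the action of $W$. Any two points of $X\cup\partial X$ lie in the closure of a common maximal flat. Each point of $\partial X$ has a \emph{type}, which is a $W$--orbit of unit vectors. The set of points of a given type is compact, and the type-preserving isometries act cocompactly on $X$.

By \cite[Thm~C]{Kle}, if a proper cocompact CAT(0) space contains a quasiflat of some dimension, then it contains a flat of that dimension. In particular $\qfrk X=n$.

\section{Top-dimensional flats}\label{sec:dimension}

Throughout this section and the next, $X$ is a proper metric space with cocompact isometry group and $\qfrk X\le n$. We let $Y$ be an injective space quasiisometric to $X$, and $\hat Y$ an asymptotic cone of $Y$. Our aim is to trap the $n$--flats of $\hat Y$ in finite polyhedra. We begin with a dimension bound, in the spirit of \cite[Prop.~3.1]{MP}.

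\begin{proposition}\label{prop:dimension}
Every compact subset of $\hat Y$ has covering dimension at most $n$.
\end{proposition}

\begin{proof}
We first show that $\dim E(S)\le n$ for each finite $S\subset\hat Y$. Otherwise, there is some $f\in E(S)$ such that $A(f)$ has at least $n+1$ bipartite components. Choose edges $x_0y_0,\dots,x_ny_n$ in distinct bipartite components, and let $S'$ be the set of their $2n+2$ endpoints. There is some $\eps>0$ such that
\[
f(u)+f(v)\ge d(u,v)+5\eps
\]
for all $u,v\in S'$, possibly equal, that do not form one of the chosen edges.

For $\omega$--almost every $j$, the set $S'$ is represented by a subset $S'_j$ of $(Y,d/\lambda_j)$ of the same cardinality, whose metric $d_j$ differs from that of $S'$ by at most $\eps$. For $t\in[-\eps,\eps]^{n+1}$, define a function on $S'_j$ by
\[
f_t(x_i)=f(x_i)+t_i,\qquad f_t(y_i)=d_j(x_i,y_i)-f_t(x_i).
\]
Since $|f_t-f|\le2\eps$, we have $f_t\in E(S'_j)$, and the map $t\mapsto f_t$ is isometric for the $\ell^\infty$--metric. As $Y$ is injective, $E(S'_j)$ embeds isometrically in $(Y,d/\lambda_j)$. Thus $Y$ contains isometric copies of arbitrarily large $\ell^\infty$--cubes of dimension $n+1$.

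Map these cubes to $X$, and translate their centres into a fixed compact set. By properness, a pointwise ultralimit of the resulting maps exists, and it is a quasiisometric embedding $\R^{n+1}\to X$. This contradicts $\qfrk X\le n$.

Now let $K\subset\hat Y$ be compact, and let $S\subset K$ be a finite $\eps$--dense subset. A 1--Lipschitz retraction to a hull of $S$ moves each point of $K$ by at most $2\eps$. Hence $K$ has continuous maps with arbitrarily small fibres to polyhedra of dimension at most $n$. It follows that $\dim K\le n$.
\end{proof}

Write $B$ for the open unit ball of $\R^n$. We shall use the following theorem of dimension theory: if a compact metric space $K$ has dimension at most $n$, then every continuous map from a closed subset of $K$ to the $n$--sphere extends over $K$ \cite[Thm~VI.4]{HW}.

\begin{proposition}\label{prop:trap}
Let $\phi_1,\phi_2:\R^n\to\hat Y$ be bilipschitz embeddings, and let $S_0\subset\hat Y$ be finite. There is a finite set $S\supset S_0$ with a hull that contains $\phi_1(B)\cup\phi_2(B)$.
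\end{proposition}

\begin{proof}
Suppose that both maps are $\kappa$--bilipschitz, and let $D$ be the closed ball of radius $1+3\kappa$ about the origin. Choose a finite set $S\supset S_0$ containing 1--dense subsets of $\phi_1(\partial D)$ and $\phi_2(\partial D)$. Let $E$ be a hull of $S$, and let $r:\hat Y\to E$ be a 1--Lipschitz retraction.

Let $\phi$ be either of the two embeddings. The bicombing gives a continuous map $h:D\times[0,1]\to\hat Y$ such that $h(x,\cdot)$ is a geodesic from $\phi(x)$ to $r\phi(x)$. When $x\in\partial D$, this geodesic has length at most two. Consider the compact set
\[
K'=h\big(\partial D\times[0,1]\big)\cup h\big(D\times\{1\}\big).
\]
Suppose that $p\in B$ has $\phi(p)\notin E$. Since $d(\phi(p),\phi(\partial D))\ge3$, we have $\phi(p)\notin K'$. Choose an open ball $U$ about $p$, with closure in $B$, such that $\phi(\bar U)$ misses $K'$.

Let $\Sigma$ be the sphere $\partial(D\times[0,1])$, so that $h(\Sigma)=\phi(D)\cup K'$. Define a continuous map $g$ from $h(\Sigma)$ to the $n$--sphere $\bar U/\partial U$ by using $\phi^{-1}$ on $\phi(\bar U)$, and sending everything else to the basepoint. The composition $gh|_\Sigma$ collapses the complement of $U\times\{0\}$, so it has degree $\pm1$.

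On the other hand, $h(D\times[0,1])$ has dimension at most $n$ by Proposition~\ref{prop:dimension}, so $g$ extends over it. Then $gh|_\Sigma$ extends over the ball $D\times[0,1]$ and has degree zero. This contradiction shows that $\phi(B)\subset E$.
\end{proof}

\section{Branching flats}\label{sec:branching}

We keep the notation of Section~\ref{sec:dimension}. Let us say that a bilipschitz embedding $\phi$ of $\R^n$ in a metric space \emph{branches along} an affine hyperplane $H$ if there is a second bilipschitz embedding $\phi'$ that agrees with $\phi$ on one closed halfspace bounded by $H$, and maps the complement of that halfspace outside $\phi(\R^n)$. The next lemma plays the role of \cite[Lem.~4.1]{MP}.

\begin{lemma}\label{lem:branch}
Suppose that $\phi:\R^n\to\hat Y$ branches along $H$. Given $s_1,\dots,s_n\in\hat Y$, define
\[
\psi(x)=\big(d(\phi(x),s_1),\dots,d(\phi(x),s_n)\big).
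\]
Then $\psi(H\cap B)$ lies in a finite union of translates of members of $\cB_n$.
\end{lemma}

\begin{proof}
Let $\phi'$ witness the branching. Proposition~\ref{prop:trap} gives a finite set containing the $s_i$, with a hull $E$ that contains $\phi(B)\cup\phi'(B)$. Since $\dim E\le n$, every open $n$--cell is an open subset of $E$.

Suppose that $x\in H\cap B$ and that $\phi(x)$ lies in an open $n$--cell. By invariance of domain, $\phi(B)$ contains a neighbourhood of $\phi(x)$ in $E$. As $\phi'(x)=\phi(x)$, the map $\phi'$ sends a neighbourhood of $x$ into $\phi(B)$, contrary to the choice of $\phi'$. Therefore $\phi(H\cap B)$ lies in the $(n-1)$--skeleton of $E$.

Let $Q$ be an open cell of dimension less than $n$. By Lemma~\ref{lem:cells} and the pigeonhole principle, either one of the $n$ functions $d(\cdot,s_i)$ is constant on $Q$, or two of them have constant sum or difference on $Q$. Since $E$ has finitely many cells, the lemma follows.
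\end{proof}

As in \cite{MP}, we now pass to a point of differentiability.

\begin{proposition}\label{prop:linear}
For each bilipschitz embedding $\phi:\R^n\to\hat Y$ there is a linear automorphism $L$ of $\R^n$ with the following properties.
\begin{enumerate}
\item If $\phi$ branches along every translate of a linear hyperplane $H$, then $LH\in\cB_n$.
\item If there is a norm with $d(\phi(x),\phi(y))=\|x-y\|$ for all $x,y$, then $\|v\|=\|Lv\|_\infty$ for all $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:trap}, the set $\phi(B)$ lies in a hull $E$ of a finite set. Being $n$--dimensional, it is not contained in the $(n-1)$--skeleton. Hence there is a nonempty open set $U\subset B$ that $\phi$ maps into an open $n$--cell. Lemma~\ref{lem:cells} provides points $s_1,\dots,s_n$ for which the map $\psi$ of Lemma~\ref{lem:branch} satisfies
\[
\|\psi(x)-\psi(y)\|_\infty=d(\phi(x),\phi(y))\qquad\text{for all }x,y\in U.
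\]
By Rademacher's theorem, $\psi$ is differentiable at some $p\in U$. Its derivative $L$ is invertible because $\psi|_U$ is bilipschitz. Property (2) follows by differentiating the displayed identity.

For (1), apply Lemma~\ref{lem:branch} to $p+H$. Of the finitely many hyperplanes it provides, those that miss $\psi(p)$ also miss a neighbourhood of it. So for $v\in H$ and small $t$, the vector $\psi(p+tv)-\psi(p)$ lies in the closed cone $\bigcup\cB_n$. Thus $LH\subset\bigcup\cB_n$. A real vector space is not a finite union of proper subspaces, so $LH\in\cB_n$.
\end{proof}

The richly branching flats of \cite{MP} are the case $|\cA|=n+1$ of the next definition.

\begin{definition}[Branching flat]\label{def:flat}
Let $\cA$ be a finite set of linear hyperplanes of $\R^n$. For each $H\in\cA$, choose a set of translates of $H$ whose union is coarsely dense. Attach a copy of $\R^{n-1}\times[0,\infty)$ to $\R^n$ isometrically along each chosen translate. The resulting length space is an \emph{$\cA$--branching flat}.
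\end{definition}

\begin{theorem}\label{thm:obstruction}
Let $X$ be a proper, cocompact, quasi-Helly metric space with $\qfrk X\le n$. If an $\cA$--branching flat of dimension $n$ embeds quasiisometrically in $X$, then some linear automorphism of $\R^n$ carries $\cA$ into $\cB_n$.
\end{theorem}

\begin{proof}
Embed the branching flat quasiisometrically in $Y$, and take an asymptotic cone based at the image of the origin. The base $\R^n$ yields a bilipschitz embedding $\phi:\R^n\to\hat Y$.

Let $H$ be a translate of a member of $\cA$. For each $j$, some half-flat is attached along a parallel hyperplane uniformly close to $\lambda_jH$. The union of the base with this half-flat is isometrically embedded in the branching flat. In the limit, $\phi$ extends to a bilipschitz embedding of $\R^n$ with a half-flat attached along $H$. So $\phi$ branches along $H$, and Proposition~\ref{prop:linear}(1) applies.
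\end{proof}

\begin{example}\label{eg:tubular}
Consider the tubular group
\[
G=\big\langle a,b,t_1,t_2,t_3,t_4\ \big|\ [a,b],\ [t_1,a],\ [t_2,b],\ [t_3,ab],\ [t_4,ab^3]\big\rangle.
\]
It is the fundamental group of a flat torus with four more flat tori glued to it along closed geodesics. The universal cover is a CAT(0) 2--complex, so $\qfrk G=2$. It contains a convex branching flat whose four directions have slopes $0,\infty,1,3$. These have cross-ratio $3$ in a suitable order, whereas the four lines of $\cB_2$ have cross-ratio $-1$, $2$ or $\frac12$ in every order. Thus $G$ is a CAT(0) group that is not quasi-Helly.
\end{example}

\section{Symmetric spaces and buildings}

Here we prove Theorem~\ref{B}.

\subsection{Exceptional types}

We first record the branching of model spaces; compare \cite[\S5]{KL}.

\begin{lemma}\label{lem:walls}
Let $F$ be a maximal flat in a model space $X$, and let $\hat X$ be an asymptotic cone based at a point of $F$. The limit of $F$ in $\hat X$ branches along every translate of every reflection hyperplane of $W$.
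\end{lemma}

\begin{proof}
Let $H\subset F$ be a reflection hyperplane. Its parallel set is a convex subset $H\times Z$ of $X$, where $Z$ is a rank-one symmetric space or a thick tree, and $F=H\times\ell$ for a line $\ell\subset Z$. Each point of $\ell$ is uniformly close to a point $z\in\ell$ at which there starts a geodesic ray whose nearest-point projection to $\ell$ is $z$. Since $Z$ is hyperbolic, its cone is a real tree. In this tree a ray branches off the limit of $\ell$ at every point. Taking products with $H$ gives the required flats.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mathcal L$ be a set of lines in the dual of $\R^n$, each spanned by a form $x_i$ or $x_i\pm x_j$. If $\mathcal L$ spans a subspace of dimension $r$, then $|\mathcal L|\le r^2$. If equality holds and $r\ge2$, then some four members of $\mathcal L$ are coplanar.
\end{lemma}

\begin{proof}
Form a graph on the indices occurring in $\mathcal L$, joining $i$ to $j$ when $x_i+x_j$ or $x_i-x_j$ spans a member of $\mathcal L$. Consider a component $c$ with $m$ vertices. The forms belonging to it span a space of dimension $r_c\in\{m-1,m\}$, and $r=\sum r_c$.

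If $r_c=m$, then $c$ contributes at most $m^2=r_c^2$ lines. If $r_c=m-1$, then by considering a spanning tree we see that its forms all vanish on a vector with entries $\pm1$. In that case it contributes no $x_i$ and at most one of each pair $x_i\pm x_j$, so at most $r_c(r_c+1)/2$ lines. Hence $|\mathcal L|\le\sum r_c^2\le r^2$.

When $r\ge2$, equality requires a single component, with $r$ vertices and all $r^2$ possible lines. These include the four coplanar lines spanned by $x_i$, $x_j$ and $x_i\pm x_j$.
\end{proof}

\begin{theorem}\label{thm:exceptional}
If the Weyl group of a model space $X$ has a factor of exceptional type, then $X$ is not quasi-Helly.
\end{theorem}

\begin{proof}
Suppose that $X$, of rank $n$, is quasiisometric to an injective space $Y$. Corresponding cones of $X$ and $Y$ are bilipschitz equivalent. By Lemma~\ref{lem:walls} and Proposition~\ref{prop:linear}, there are linear coordinates on $\R^n$ in which every root is proportional to some $x_i$ or $x_i\pm x_j$. So Lemma~\ref{lem:count} applies to the root lines of each irreducible factor.

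Types $G_2$, $F_4$, $E_7$ and $E_8$ have $6$, $24$, $63$ and $120$ root lines, which exceed $4$, $16$, $49$ and $64$ respectively. Type $E_6$ has exactly $36$. However, its rank-two subsystems have type $A_1\times A_1$ or $A_2$, so no four of its root lines are coplanar.
\end{proof}

\subsection{Classical types}\label{sec:classical}

Let $X$ be an irreducible, non-Euclidean model space of non-exceptional type. If the type is $B_n$ or $D_n$, set $M=X$. Otherwise the type is $A_{n-1}$, and we set $M=X\times\R$. In either case, fix orthonormal coordinates on $\R^n$ in which $W$ acts by signed permutations. In the second case we take $W$ to be the symmetric group, so that the factor $\R$ has direction $(1,\dots,1)$.

Let $\Xi\subset\partial M$ be the compact set of points whose type is that of one of the basis vectors $\pm e_i$. Given a basepoint $o$, write $b_\xi$ for the Busemann function centred at $\xi$ that vanishes at $o$. It is convex and 1--Lipschitz, and depends continuously on $\xi$. Two boundary points are \emph{opposite} if they are joined by a geodesic line.

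\begin{lemma}\label{lem:xi}
The set $\Xi$ has the following properties.
\begin{enumerate}
\item If $\xi,\eta\in\Xi$ are not opposite, then $b_\xi$ is non-increasing along every ray towards $\eta$.
\item The quantity $d_\infty(x,y)=\sup_{\xi\in\Xi}(b_\xi(x)-b_\xi(y))$ equals the $\ell^\infty$--distance from $x$ to $y$ in any maximal flat containing them. In particular, $d_\infty$ is a metric bilipschitz to $d$.
\item If $\xi,\eta\in\Xi$ are opposite, then $\inf_M(b_{\xi'}+b_{\eta'})$ is bounded below uniformly over all $(\xi',\eta')$ in some neighbourhood of $(\xi,\eta)$ in $\Xi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a unit-speed ray. Choose a maximal flat whose boundary contains $\xi$ and $c(\infty)$, and let $e$ and $v$ be the corresponding unit vectors. As $c$ stays a bounded distance from a ray in that flat, the convex function $b_\xi\circ c$ has asymptotic slope $-\langle e,v\rangle$. Hence
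\[
b_\xi(c(t))-b_\xi(c(0))\le-t\langle e,v\rangle\le t\|v\|_\infty.
\]
In (1), both $e$ and $v$ are signed basis vectors and $e\ne-v$, so $\langle e,v\rangle\ge0$. In (2), apply the inequality to a ray from $y$ through $x$ in the given flat, noting that $\|v\|_\infty$ depends only on the type. Equality is attained by some $\xi$ in the boundary of that flat.

For (3), let $z$ lie on a line joining $\xi$ to $\eta$. We claim that every nearby pair $(\xi',\eta')$ is joined by a line passing within distance one of $z$. If $X$ is a building, then only finitely many directions at $z$ point to $\Xi$. So $\xi'$ and $\eta'$ define the same directions at $z$ as $\xi$ and $\eta$, and the rays from $z$ towards them form a line. If $X$ is a symmetric space, then the opposite pairs of given types form an open orbit of the identity component of the isometry group. So $(\xi',\eta')=g(\xi,\eta)$ for some $g$ close to the identity. This proves the claim. By the triangle inequality, $b_{\xi'}+b_{\eta'}$ attains its minimum at every point of a line joining $\xi'$ to $\eta'$, and (3) follows.
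\end{proof}

For buildings and classical groups, $d_\infty$ is the metric considered by Haettel \cite{Hae22,Hae24}. Its balls are intersections of horoballs, so the following statement about horoballs will give coarse injectivity.

\begin{lemma}\label{lem:horoballs}
There is a constant $C\ge0$ with the following property. Let $\cF$ be a family of functions of the form $b_\xi+c$, with $\xi\in\Xi$ and $c\in\R$, such that $\inf_M(b+b')\le0$ for all $b,b'\in\cF$. If the function $f=\sup\cF$ is finite and attains a minimum, then $\min f\le C$.
\end{lemma}

\begin{proof}
Otherwise there are families $\cF_j$ whose suprema $f_j$ attain minima $\delta_j\to\infty$ at points $x_j$. By cocompactness we may assume that $x_j$ converges, and we take its limit as the basepoint $o$. Call $b\in\cF_j$ \emph{active} if $b(x_j)\ge\delta_j-1$, and let $\Xi_j$ be the set of centres of active functions. After passing to a subsequence, the $\Xi_j$ converge in the Hausdorff sense to a nonempty compact set $\Xi_\infty\subset\Xi$.

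For large $j$, every active function has $b(o)\ge\delta_j-2$. The hypothesis then gives $\inf_M(b_\xi+b_\eta)\le4-2\delta_j$ for all $\xi,\eta\in\Xi_j$. By Lemma~\ref{lem:xi}(3), no two points of $\Xi_\infty$ are opposite.

For $\eta\in\Xi_\infty$, let $y_\eta$ be the point at distance $\frac13$ from $o$ towards $\eta$. By Lemma~\ref{lem:xi}(1), we have $b_\xi(y_\eta)\le0$ for all $\xi\in\Xi_\infty$, and the inequality is strict for $\xi$ in a neighbourhood of $\eta$. Finitely many of these neighbourhoods cover $\Xi_\infty$. Taking successive midpoints of the corresponding points $y_\eta$ and using convexity, we obtain a point $y$ with $d(o,y)\le\frac13$ such that $b_\xi(y)<0$ for all $\xi\in\Xi_\infty$. By compactness there is some $\eps>0$ such that $b_\xi(y)\le-\eps$ for all $\xi\in\Xi_j$, once $j$ is large.

For large $j$, it follows that $b(y)\le\delta_j-\frac\eps2$ for every active $b\in\cF_j$. Every other $b\in\cF_j$ satisfies $b(y)\le\delta_j-1+d(x_j,y)\le\delta_j-\frac12$. Thus $f_j(y)<\delta_j$, which is a contradiction.
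\end{proof}

\begin{proposition}\label{prop:coarse}
The space $(M,d_\infty)$ is coarsely injective.
\end{proposition}

\begin{proof}
Given a nonempty compatible family $(p_i,r_i)$, set
\begin{equation}\label{eq:family}
\cF=\{\,b_\xi-b_\xi(p_i)-r_i\,\}_{\xi\in\Xi,\ i}.
\end{equation}
The sum of the functions indexed by $(\xi,i)$ and $(\eta,j)$ has value at most $d_\infty(p_i,p_j)-r_i-r_j\le0$ at $p_i$. The supremum of $\cF$ is $\sup_i(d_\infty(\cdot,p_i)-r_i)$. This is finite by compatibility, and it is continuous and proper. Now apply Lemma~\ref{lem:horoballs}.
\end{proof}

In type $A$ it remains to remove the factor $\R$. We do so by passing to the bisector of two boundary points.

\begin{theorem}\label{thm:classical}
If the Weyl group of a model space has no factor of exceptional type, then the space is quasi-Helly.
\end{theorem}

\begin{proof}
Euclidean spaces are quasi-Helly, and so are finite products of quasi-Helly spaces. In view of Proposition~\ref{prop:coarse}, we need only consider an irreducible space $X$ of type $A_{n-1}$, with $M=X\times\R$.

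Choose $\xi,\eta\in\Xi$ with the types of $e_1$ and $-e_1$ respectively, and set $\beta=b_\eta-b_\xi$. Let $\tau_t$ be the translation along the factor $\R$ that adds $t$ to every coordinate. Then
\[
\beta(\tau_tx)=\beta(x)+2t\qquad\text{and}\qquad d_\infty(x,\tau_tx)=|t|.
\]
Hence $Z=\beta^{-1}(0)$ is the graph of a Lipschitz function $X\to\R$, and $(Z,d_\infty)$ is bilipschitz to $X$. We show that it is coarsely injective.

Let $(p_i,r_i)$ be a nonempty compatible family in $Z$. Since $b_\xi=b_\eta$ on $Z$, we can define
\[
m=\sup_i\,(b_\xi(p_i)-r_i)=\sup_i\,(b_\eta(p_i)-r_i),
\]
which is finite by compatibility. Add the function $b_\xi-m$ to the family \eqref{eq:family}. Its sum with any function indexed by $i$ is non-positive at $p_i$, and its sum with itself is unbounded below. Lemma~\ref{lem:horoballs} therefore gives a point $x$ in the set
\[
K=\{y\in M: d_\infty(y,p_i)\le r_i+C\text{ for all }i\}
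\]
with $b_\xi(x)\le m+C$. On $K$ we have $b_\eta\ge m-C$, so $\beta(x)\ge-2C$. Exchanging the roles of $\xi$ and $\eta$ gives $x'\in K$ with $\beta(x')\le2C$.

The set $K$ is an intersection of horoballs, so it is convex and hence connected. It therefore contains a point $y$ with $|\beta(y)|\le2C$. The point $\tau_{-\beta(y)/2}(y)$ lies in $Z$, and its $d_\infty$--distance from each $p_i$ is at most $r_i+2C$.
\end{proof}

\section{Uniform lattices}

In this section $k$, $\mathbf G$, $W$, $n\ge2$ and $\Gamma$ are as in Theorem~\ref{C}. We write $G=\mathbf G(k)$, and $X$ for the symmetric space or Bruhat--Tits building of $G$. Both obstructions below come from applying Proposition~\ref{prop:linear} to a well-chosen flat: a generic one for injectivity, and a periodic one for the Helly property.

\subsection{Injective lattices}

We use two standard results from ergodic theory. Kingman's theorem says that if $(c_m)$ is a non-negative, integrable, subadditive cocycle over a probability-preserving transformation, then $c_m/m$ converges almost everywhere and in $L^1$ \cite{Kin}. Mautner's lemma says that in a continuous unitary representation, a vector fixed by $a$ is fixed by every $u$ with $a^mua^{-m}\to1$ \cite[\S II.3]{Mar}.

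\begin{theorem}\label{thm:injective}
The lattice $\Gamma$ is injective if and only if $W$ has type $B_n$ or $D_n$.
\end{theorem}

\begin{proof}
The group $G$ preserves types in $\partial X$. So in types $B_n$ and $D_n$ it preserves $d_\infty$. By Proposition~\ref{prop:coarse}, the action of $\Gamma$ on the injective hull of $(X,d_\infty)$ is then metrically proper and cobounded.

Conversely, suppose that $\Gamma$ acts metrically properly and coboundedly on an injective space $Y$. Let $\mathbf S$ be a maximal $k$--split torus, let $F\subset X$ be its flat, and let $o\in F$. Evaluating the cocharacters of $\mathbf S$ at a fixed element of $k^\times$ of absolute value less than one gives a homomorphism $a:\Z^n\to G$. Identify $F$ with $\R^n$ so that $a(v)o=v$. Each $w\in W$ has a representative $\dot w$ in the subgroup generated by the root groups, and $\dot wa(v)\dot w^{-1}=a(wv)$ \cite{BT}.

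Fix $y_0\in Y$ and a relatively compact Borel fundamental domain $\Omega$ for the left action of $\Gamma$ on $G$. Define $\pi:G\to Y$ by sending $\gamma\Omega$ to $\gamma y_0$, and put $\rho(g,h)=d(\pi(g),\pi(h))$. By the \v Svarc--Milnor lemma, there is a quasiisometry $X\to Y$ that sends $go$ uniformly close to $\pi(g)$. In particular, for each $h\in G$, the function $g\mapsto\rho(g,gh)$ is a bounded Borel function on the probability space $\Gamma\backslash G$.

For $v\in\Z^n$, Kingman's theorem shows that
\[
N_v(g)=\lim_{m\to\infty}\tfrac1m\,\rho\big(g,\,ga(mv)\big)
\]
exists almost everywhere and in $L^1(\Gamma\backslash G)$. The function $N_v$ is bounded. Multiplying either argument of $\rho$ on the right by a fixed element changes its value by a bounded amount. So almost everywhere we have
\[
N_v(ga(u))=N_v(g)\qquad\text{and}\qquad N_{wv}(g)=N_v(g\dot w)
\]
for all $u\in\Z^n$ and $w\in W$. Every root group is contracted by some $a(u)$. By the first identity and Mautner's lemma, $N_v$ is invariant under all root groups, and hence under $\dot w$. The second identity now gives $N_{wv}=N_v$ almost everywhere. Since $N_{lv}=lN_v$ for positive integers $l$, the definition extends to $v\in\Q^n$.

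Let $u,v\in\Q^n$, and let $m$ tend to infinity through the factorials. Right multiplication by $a(mu)$ preserves both the measure and $N_v$, so
\[
\tfrac1m\,\rho\big(ga(mu),\,ga(mu+mv)\big)\longrightarrow N_v(g)
\]
in $L^1$. Along a subsequence $(\lambda_j)$, the convergence holds almost everywhere for all $u$ and $v$ at once. Fix some $g$ for which this convergence and all the identities $N_{wv}(g)=N_v(g)$ hold.

In the cone $\hat Y=\lim_\omega(Y,d/\lambda_j,\pi(g))$, the flat $gF$ gives a bilipschitz embedding $\phi:\R^n\to\hat Y$ with $d(\phi(u),\phi(u+v))=N_v(g)$ for all rational $u$ and $v$. By continuity, the metric pulled back by $\phi$ is translation-invariant, homogeneous and $W$--invariant. It therefore comes from a $W$--invariant norm. By Proposition~\ref{prop:linear}(2), this is the $\ell^\infty$--norm in suitable linear coordinates. In those coordinates $W$ is a group of signed permutations.

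Finally, $W$ is generated by reflections and acts irreducibly. So the graph on $\{1,\dots,n\}$ whose edges record the reflections $x_i\leftrightarrow\pm x_j$ in $W$ is connected. After changing the signs of coordinates along a spanning tree, $W$ contains the symmetric group. That group fixes a nonzero vector, so $W$ contains a further reflection, of the form $x_i\leftrightarrow-x_j$ or $x_i\mapsto-x_i$. It follows that $W$ contains the group of type $D_n$, which has index two in the group of all signed permutations. Hence $W$ has type $D_n$ or $B_n$.
\end{proof}

\subsection{Helly lattices}

We need two further results from the literature.

\begin{theorem}[\cite{HaeA}]\label{thm:rational}
If a group acts properly and cocompactly on a locally finite Helly graph, then the stable translation length $\lim_m d(y,g^my)/m$ of every element $g$ is rational.
\end{theorem}

This is stated in \cite{HaeA} for Helly graphs with finite-dimensional injective hull. Helly graphs of bounded valence have that property \cite{Lan,CCGHO}.

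\begin{theorem}[{\cite[Thm~2]{PR}}]\label{thm:generic}
Let $\mathbf H$ be a connected semisimple real algebraic group. Every Zariski-dense subgroup of $\mathbf H(\R)$ contains a regular, $\R$--regular element $\gamma$ that generates a Zariski-dense subgroup of the maximal torus $\mathbf T=Z_{\mathbf H}(\gamma)^\circ$.
\end{theorem}

We use $\R$--regularity only through its consequence that $\mathbf T$ contains a maximal $\R$--split torus.

\begin{theorem}\label{thm:helly}
The lattice $\Gamma$ is Helly if and only if $W$ has type $B_n$ or $D_n$ and $k$ is non-archimedean.
\end{theorem}

\begin{proof}
Suppose that $k$ is non-archimedean and that $W$ has type $B_n$ or $D_n$. Adding walls if necessary subdivides $X$, $G$--invariantly, into a locally finite building of type $\tilde C_n$, which need not be thick. The thickening of such a building is a Helly graph \cite{CCGHO,Hae24}, so $\Gamma$ is Helly.

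By Theorem~\ref{thm:injective}, it remains to rule out that $k$ is archimedean and $\Gamma$ acts properly and cocompactly on a locally finite Helly graph. Suppose that it does, and let $Y$ be the injective hull of the vertex set. Regard $G$ as a real algebraic group, restricting scalars if $k=\mathbf C$. By Borel's density theorem, Theorem~\ref{thm:generic} applies to $\Gamma$. Let $\gamma$ and $\mathbf T$ be as in that theorem, and let $\mathbf S\subset\mathbf T$ be a maximal $\R$--split torus, with flat $F\subset X$.

Each $t\in\mathbf T(\R)$ acts on $F$ as a translation by some vector $\lambda(t)$. If $\tilde\alpha$ is a root of $\mathbf T$ whose restriction to $\mathbf S$ is $\alpha$, then $\alpha(\lambda(t))=\log|\tilde\alpha(t)|$. A uniform lattice meets the centraliser of each of its elements in a uniform lattice \cite[Lem.~1.14]{Rag}. Hence $\Lambda=\lambda(\Gamma\cap\mathbf T(\R))$ is a lattice in the translation space $\R^n$ of $F$, and the kernel of $\lambda$ on $\Gamma\cap\mathbf T(\R)$ is finite.

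The stable translation length in $Y$ is homogeneous and subadditive on the abelian group $\Gamma\cap\mathbf T(\R)$, and it is comparable to $|\lambda(\cdot)|$. It therefore defines a norm $\|\cdot\|$ on $\R^n$, which is rational on $\Lambda$ by Theorem~\ref{thm:rational}. In a cone of $Y$ with fixed basepoint and factorial scaling sequence, $F$ gives an embedding $\phi$ with $d(\phi(u),\phi(v))=\|u-v\|$. Indeed, this holds by definition for $u,v\in\Lambda\otimes\Q$, and in general by continuity.

By Lemma~\ref{lem:walls} and both parts of Proposition~\ref{prop:linear}, there are linear coordinates $x_1,\dots,x_n$ such that $\|\cdot\|=\max|x_i|$ and every restricted root is proportional to some $x_i$ or $x_i\pm x_j$. The form $x_i$ agrees with the norm on an open cone, and the points of $\Lambda$ in that cone span $\Lambda\otimes\Q$. So each $x_i$ is rational on $\Lambda$. Thus every restricted root is a real multiple of a form that is rational on $\Lambda$.

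Since the root system is irreducible of rank at least two, it has linearly independent roots $\alpha$ and $\beta$ whose sum is a root. Write $\alpha=s\alpha_0$, $\beta=t\beta_0$ and $\alpha+\beta=r\delta_0$, where $\alpha_0$, $\beta_0$ and $\delta_0$ are rational forms. Then $\delta_0$ is a rational combination of $\alpha_0$ and $\beta_0$, so $s/r$ and $t/r$ are rational. It follows that $\alpha(\lambda(\gamma))$ and $\beta(\lambda(\gamma))$ both lie in $r\Q$. Hence $(p\alpha+q\beta)(\lambda(\gamma))=0$ for some integers $p$ and $q$, not both zero.

Let $\chi=\tilde\alpha^p\tilde\beta^q$, where $\tilde\alpha$ and $\tilde\beta$ are roots of $\mathbf T$ restricting to $\alpha$ and $\beta$. Let $\bar\chi$ be its Galois conjugate. The character $\chi\bar\chi$ of $\mathbf T$ is nontrivial, because its restriction to $\mathbf S$ is $2(p\alpha+q\beta)$. But its value at $\gamma$ is $|\chi(\gamma)|^2=1$. This contradicts the Zariski-density of $\langle\gamma\rangle$ in $\mathbf T$.
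\end{proof}

\end{document}
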